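\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cM}{{\cal M}}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\hd}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\pf}{\medskip\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\Box$}

\begin{document}

\title{Stable isotopy of branch curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $D_1,D_2$ be homologous Hurwitz curves in a rational ruled
surface, with equally many nodes and cusps, and suppose that both are branch
curves of generic $N$--sheeted coverings. Auroux asked in 2004 whether they
become isotopic after a fibre sum with a complex branch curve. We show that
the answer is negative. We also find all the missing invariants when the
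genus $g$ of the curves lying over the fibres satisfies $6\le g\le N-12$:
they are the numbers of reducible fibres of each type. This range contains the
branch curves of high degree of all closed integral symplectic $4$--manifolds.
For the proof we identify the Hurwitz space, up to codimension two, with the
complement of a discriminant in a projective bundle over the universal Picard
variety. This gives generators for the second homology of the group of
liftable braids, and an algebraic curve whose braid monodromy is the whole of
that group.
\end{abstract}

\section*{Introduction}

Every closed integral symplectic $4$--manifold is a covering of $\PP^2$
branched along a Hurwitz curve [Au1, AuKa]. One would therefore like to
classify such branch curves. Here we classify them up to stabilization by
complex curves, in the range of degrees which is relevant to symplectic
geometry.

\hd{0.1. Definition.} A {\it Hurwitz curve} in the ruled surface
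$\FF_n\to\PP^1$ is a compact oriented real surface $D$ which is smooth and
positively transverse to the fibres, except at finitely many points lying in
distinct fibres. At these points, in oriented coordinates $x$ on the base and
$y$ on the fibre, $D$ is given by $y^2=x$ (a {\it tangency}), $y^2=x^2$ or
$y^2=\bar x^2$ (a {\it positive} or {\it negative node}), or $y^2=x^3$
(a {\it cusp}). Isotopies are taken through Hurwitz curves.

An {\it $(N,g)$--curve} is a Hurwitz curve of degree $d=2g-2+2N$ over $\PP^1$,
together with an epimorphism $\pi_1(\FF_n\setminus D)\to S_N$, given up to
conjugation, which sends meridians to transpositions. The two local meridians
must go to disjoint transpositions at a node and to non--commuting ones at a
cusp.

\bigskip

An $(N,g)$--curve defines a smooth $N$--sheeted branched covering
$X\to\FF_n$. The composition $X\to\PP^1$ is a Lefschetz fibration of genus $g$,
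not necessarily relatively minimal, with one singular fibre for each tangency.
A reducible fibre has two components; its {\it type} is the unordered pair
$\{(N',g'),\,(N-N',g-g')\}$ of their degrees and genera. Two $(N,g)$--curves
$D\subset\FF_n$, $D'\subset\FF_{n'}$ can be glued along regular fibres so that
the coverings match. The resulting {\it fibre sum} $D\#D'\subset\FF_{n+n'}$ is
again an $(N,g)$--curve.

\hd{Question} (Auroux [Au2, Question 3.13]). {\it Let $D_1,D_2\subset\FF_n$ be
homologous $(N,g)$--curves with the same numbers of cusps and nodes. Is there
a complex $(N,g)$--curve $C$ such that $D_1\#C$ and $D_2\#C$ are isotopic?}

\bigskip

Kharlamov and Kulikov [KhKu] proved that such a complex curve exists if it is
not required to be compatible with the coverings. This gives a positive answer
for $N=2$; the case $N\ge3$ was left open in [Au2]. Two other results are close
to the question. Irreducible cuspidal Hurwitz curves were classified up to
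regular homotopy in [AuKuSh], again without regard to coverings. Auroux [Au3]
classified Lefschetz fibrations with a section up to fibre sums with a
universal fibration, which is defined by a word in the mapping class group
rather than holomorphically. Our main result is the following.

\hd{0.2. Theorem.} {\it Let $g\ge6$ and $N\ge g+12$. There is a complex
$(N,g)$--curve $C\subset\FF_0$ such that all the $k$--fold sums
$C_k=C\#\dots\#C$ are isotopic to complex curves, and which has the following
property. Let $D_1,D_2\subset\FF_n$ be homologous $(N,g)$--curves with the same
numbers of cusps, of positive nodes and of negative nodes. Then $D_1\#C_k$ and
$D_2\#C_k$ are isotopic for large $k$ if and only if $D_1$ and $D_2$ have the
same number of reducible fibres of each type.}

\bigskip

Reducible fibres are a familiar invariant of Lefschetz fibrations. The next
theorem says that their number is not determined by the numerical data of the
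curve, and that it obstructs isotopy even though an isotopy is not asked to
respect the coverings. So the answer to the Question is no.

\hd{0.3. Theorem.} {\it Let $g\ge6$ and $N\ge g+12$. There are homologous
$(N,g)$--curves $D_1,D_2\subset\FF_0$ without negative nodes, with the same
numbers of cusps and nodes, such that $D_1\#C'$ and $D_2\#C'$ are not isotopic
for any $(N,g)$--curve $C'$, complex or not.}

\bigskip

For the covering of [AuKa] attached to $(X,\omega)$ and to a large integer $l$
one has $N=l^2[\omega]^2$ and $2g-2=N+l\,K_X\cdot[\omega]$. Hence its branch
curve, viewed in $\FF_1$, lies in our range. For large even $l$ it has no
reducible fibre [Sm]. Thus the answer is yes for these curves, which were the
motivation for the Question.

Section 1 reduces both theorems to properties of the group $\Gamma$ of liftable
braids. The use of a universal word there follows [KhKu, Au3], and the central
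extension in 1.4 goes back to Conway and Parker (see [FrVo]). In Section 2 we
study $H_1(\Gamma)$ and $H_2(\Gamma)$ by means of the universal Picard variety
(cf.\ [DiEd] for rational homology of Hurwitz spaces of large degree). In
Section 3 we construct the curve $C$. The proofs are completed in Section 4.
Throughout, $g\ge6$, $N\ge g+12$, and homology has integer coefficients.

\section{Liftable braids and universal words}

\noindent{\bf 1.1. Braid monodromy}

\smallskip\noindent
We use the theorem of Clebsch and Hurwitz in the following form [Kl]: {\it the
braid group acts transitively on the tuples of transpositions which generate
a given symmetric group and have a given length and product.}

Let ${\bf B}$ be the $d$--string braid group of the sphere. It acts on the
right, transitively, on the conjugacy classes of $d$--tuples of transpositions
which generate $S_N$ and have product $1$. Let $\Gamma\subset{\bf B}$ be the
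stabilizer of the class of
$$\theta=\big(\underbrace{(12),\dots,(12)}_{2g+2},\ (13),(13),\ \dots,\
(1N),(1N)\big).$$
Let $h$ be the positive half twist along an arc joining two of the $d$ points,
and let $\tau,\tau'$ be the monodromies around its ends, measured from its
midpoint. We call {\it letters} the elements
$$h\ \hbox{ if }\tau=\tau',\qquad h^{\pm2}\ \hbox{ if }\tau,\tau'
\hbox{ are disjoint},\qquad h^3\ \hbox{ if }\tau\tau'\ne\tau'\tau .$$
They belong to $\Gamma$. Since $d>4$, a letter determines its arc and its
exponent. The {\it type} of a letter is one of the following: cusp, positive
node, negative node, tangency with irreducible fibre, tangency with a reducible
fibre of a given type. Tangencies of type $\{(1,0),(N-1,g)\}$ will be called
{\it exceptional}. Denote by $\cE$ the set of all cusps, positive nodes,
irreducible tangencies and exceptional tangencies.

Put $a^b=b^{-1}ab$. Let $\cM$ be the monoid of words in the letters modulo
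the Hurwitz moves $a\cdot b=b\cdot a^b$. The product of a word, and the number
of its letters of each type, are well defined on $\cM$. The group $\Gamma$ acts
on $\cM$ by simultaneous conjugation.

The braid monodromy of an $(N,g)$--curve in $\FF_n$ is a word with product
$z^n$, where $z\in{\bf B}$ is the full twist, a central element of order two.
Every such word occurs, and fibre sum corresponds to concatenation. Two curves
in $\FF_n$ are isotopic iff their words are related by Hurwitz moves and a
simultaneous conjugation in ${\bf B}$. This dictionary is standard; see [KhKu]
for curves disjoint from a section. No section is needed, because the identity
component of the diffeomorphism group of a sphere with $d$ marked points is
contractible, the group of orientation preserving automorphisms of an
$S^2$--bundle over $S^2$ is connected, and a simple covering of degree $N\ge3$
has no automorphisms.

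If $D$ has $t$ tangencies, $\nu_\pm$ nodes of the two signs and $\kappa$ cusps,
then counting the zeros of the fibrewise discriminant gives
\begin{equation}
t+2(\nu_+-\nu_-)+3\kappa=\frac{d-1}{d}\,D^2 .
\end{equation}

\hd{1.2. Lemma.} {\it Two letters of the same type are conjugate in $\Gamma$.}

\pf Write them as $b_i\sigma_1^mb_i^{-1}$, $i=1,2$, where $\sigma_1$ is the
first standard generator, and let $\theta b_i=(\tau_i,\tau_i',\rho_i)$, where
$\rho_i$ is a $(d-2)$--tuple. It suffices to find a braid $c$ on the last $d-2$
strings which takes $\theta b_1$ to $\theta b_2$ up to renumbering the sheets.
Indeed, $b_1cb_2^{-1}\in\Gamma$ then conjugates one letter to the other.

For an irreducible tangency $\rho_i$ generates a transitive group, hence $S_N$.
The same holds for a node or a cusp, since the group generated by $\rho_i$
contains $\tau_i\tau_i'$. Renumber the sheets so that
$(\tau_1,\tau_1')=(\tau_2,\tau_2')$. Then $\rho_1$ and $\rho_2$ have the same
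product, and the Clebsch--Hurwitz theorem applies.

For a reducible tangency the group generated by $\rho_i$ has two orbits, joined
by $\tau_i$. Renumber so that the orbits, with their genera, and the
transpositions $\tau_i$ agree. Sort the entries of $\rho_i$ into two commuting
blocks according to the orbit. The length of each block is determined by the
type, and its product is $1$. Apply the same theorem to each block. \qed

\bigskip

We say that a word $U$ is {\it universal} if its product is $1$, and its letters
lie in $\cE$, represent all four types in $\cE$, and generate $\Gamma$.

\hd{1.3. Lemma.} {\it A universal word $U$ is central in $\cM$ and is fixed by
$\Gamma$. For every $a\in\cE$ there is a word $U_a$ with letters in $\cE$ such
that $U=a\cdot U_a=U_a\cdot a$.}

\pf If $w$ is a word with product $p$ and $a$ is a letter, then
$a\cdot w=w\cdot a^p$ and $w\cdot a=a\cdot w^a$. The first identity shows that
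$U$ is central, and that $U=a\cdot U'$ implies $U=U'\cdot a$. So $U$ is
invariant under cyclic permutations. By the second identity,
$U=U'\cdot a=U^a$. Thus $U$ is fixed by each of its letters, hence by $\Gamma$.
By Lemma 1.2, every $a\in\cE$ is a letter of some $U^\gamma$,
$\gamma\in\Gamma$, and the last assertion follows. \qed

\bigskip

Two commuting elements $a,\gamma\in\Gamma$ define a homomorphism
$\ZZ^2\to\Gamma$, and so a class $a\wedge\gamma\in H_2(\Gamma)$.

\hd{1.4. Proposition.} {\it Let $U$ be a universal word.

\noindent (a) Suppose that $H_2(\Gamma)$ is generated by the classes
$a\wedge\gamma$ with $a\in\cE$. If two words $w,w'$ have the same product and
the same number of letters of each type, then $w\cdot U^k=w'\cdot U^k$ for all
large $k$.

\noindent (b) Suppose that $H_1(\Gamma)$ is finite. Then for some $m,k\ge1$
there is a word $W$ with letters in $\cE$ and product $1$ which has as many
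cusps and nodes as $U^k$, but $m$ more exceptional tangencies and $m$ fewer
irreducible ones.}

\pf Let $\hat\Gamma$ be the group with generators $e_a$, $a\in\cE$, and
relations $e_ae_b=e_be_{a^b}$. It has an epimorphism
$\pi:\hat\Gamma\to\Gamma$, $e_a\mapsto a$, and
\begin{equation}
u^{-1}e_au=e_{a^{\pi(u)}}\qquad (u\in\hat\Gamma).
\end{equation}
So $Z=\ker\pi$ is central. By Lemma 1.2, $H_1(\hat\Gamma)=\ZZ^4$, the
coordinates being the exponent sums of the four types.

(a) The sequence $H_2(\Gamma)\to Z\to H_1(\hat\Gamma)$ is exact. Its first map
sends $a\wedge\gamma$ to the commutator of lifts of $a$ and $\gamma$, which is
trivial by (2). Hence $\hat\Gamma\to\Gamma\times\ZZ^4$ is injective.

Invert the central element $U$ of $\cM$. By Lemma 1.3 the letters of $\cE$
become invertible, so we get a homomorphism $\hat\Gamma\to\cM[U^{-1}]$.
For any letter $c$ and any $u\in\hat\Gamma$ we have, in $\cM[U^{-1}]$,
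$$u\cdot c=c\cdot u^c,\qquad
c^{\pi(u)}=u^{-1}\cdot c\cdot u=c\cdot\big((u^c)^{-1}u\big).$$
Here $u\mapsto u^c$ is the automorphism $e_a\mapsto e_{a^c}$ of $\hat\Gamma$,
which preserves the exponent sums.

Choose one letter of each type not in $\cE$. By Hurwitz moves bring the letters
of $w$ which are not in $\cE$ to the left, sorted by type. By Lemma 1.2 and the
second identity, replace each of them by the chosen letter times an element of
$\hat\Gamma$ with zero exponent sums. Move these elements to the right by the
first identity. We obtain $w=c_1\cdots c_j\cdot u$, and likewise
$w'=c_1\cdots c_j\cdot u'$ with the same $c_i$. The elements
$u,u'\in\hat\Gamma$ have the same image in $\Gamma\times\ZZ^4$, so they are
equal. Thus $w=w'$ in $\cM[U^{-1}]$, which is the assertion.

(b) Let $s$ be an exceptional and $a$ an irreducible tangency, and let
$m=|H_1(\Gamma)|$. Then $s^ma^{-m}=\pi(v)$ for some
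$v\in[\hat\Gamma,\hat\Gamma]$. Write $e_s^me_a^{-m}v^{-1}$ as a product of
generators and of $k$ inverses of generators. Replacing each $e_b$ by $b$ and
each $e_b^{-1}$ by $U_b$ gives the word $W$. \qed

\hd{1.5. Lemma.} {\it Let $U$ be universal, let $w,w'$ be words and
$b\in{\bf B}$. If $(w\cdot U)^b$ is related to $w'$ by Hurwitz moves, then
$b\in\Gamma$. In particular, $w\cdot U$ and $w'$ have the same number of letters
of each type.}

\pf Put $\theta'=\theta b^{-1}$. For any tuple, Hurwitz moves take words in its
letters to words in its letters. Hence all the entries of $w\cdot U$ are
letters for $\theta'$ as well. By Lemma 1.3, so are all the elements of $\cE$.

The tuple $\theta$ consists of $N-1$ constant blocks. The half twists between
neighbouring points of a block lie in $\cE$, so $\theta'$ is constant on each
block. Any two blocks are joined by an arc, passing on the side of the base
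point, along which the cube of the half twist is a cusp. So the $N-1$ values of
$\theta'$ are pairwise non--commuting transpositions. Since $N-1\ge4$, they have
a sheet in common. Thus $\theta'$ is conjugate to $\theta$. \qed

\section{Hurwitz spaces and Picard bundles}

In this section we verify the homological hypotheses of Proposition 1.4.

\hd{2.1. Theorem.} {\it (a) The set $\cE$ generates $\Gamma$.

\noindent (b) $H_2(\Gamma)$ is generated by the classes $a\wedge\gamma$ with
$a\in\cE$.

\noindent (c) $H_1(\Gamma)$ is finite.}

\hd{2.2. The universal Picard variety}

\smallskip\noindent
Let $\cH$ be the Hurwitz space of simply branched coverings
$f:\Sigma\to\PP^1$ of degree $N$ and genus $g$. It is a connected unramified
covering of the space of $d$--point subsets of $\PP^1$, and
$\pi_1(\cH)=\Gamma$.

Let ${\cal J}$ be the smooth stack of pairs $(\Sigma,L)$, where $\Sigma$ is a
smooth curve of genus $g$ and $L$ is a line bundle of degree $N$. Its
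fundamental group is an extension of the mapping class group $\Mod_g$ by
$H_1(\Sigma)$. A family of such pairs over a closed oriented surface has three
characteristic numbers $e^2,\ e\cdot c,\ c^2$. Here $e$ and $c$ are the first
Chern classes of the vertical cotangent bundle and of $L$ on the total space.
We need a theorem of Ebert and Randal-Williams [EbRW]: {\it for $g\ge6$ one has
$H_1({\cal J})=0$ and $H_2({\cal J})\cong\ZZ^3$, and the three characteristic
numbers span $H^2({\cal J};\mathbb{Q})$.}

Let $B$ be the smooth irreducible variety of isomorphism classes of pairs
$(\Sigma,L)$ such that no non--trivial automorphism of $\Sigma$ preserves $L$,
and
\begin{equation}
H^1(\Sigma,L(-Z))=0\quad\hbox{for every effective divisor $Z$ of degree }6 .
\end{equation}
By (3), $h^0(L)=N-g+1$, and every effective divisor of degree at most $6$
imposes independent conditions on $H^0(L)$. Let $P\to B$ be the bundle of
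projective spaces with fibres
$P_{(\Sigma,L)}=\PP\big(H^0(L)\oplus H^0(L)\big)$. Let $\Delta\subset P$ be the
set of pairs $(s_1,s_2)$ which do not define a simply branched covering
$(s_1:s_2)$ of degree $N$. Then $P\setminus\Delta$ is an open subset of $\cH$.

\hd{2.3. Lemma.} {\it (a) For every $\Sigma$, the bundles $L$ with
$(\Sigma,L)\notin B$ have codimension at least $2$ in $\Pic^N(\Sigma)$.

\noindent (b) The complement of $P\setminus\Delta$ in $\cH$ has codimension at
least $2$.}

\pf (a) If (3) fails, then $L=K_\Sigma(Z-Z')$ with $Z'$ effective of degree
$2g+4-N$. These bundles depend on at most $2g+10-N\le g-2$ parameters. The
bundles preserved by a non--trivial automorphism depend on at most
$(g+1)/2\le g-2$ parameters, this being a bound for the genus of the quotient
curve.

(b) Since $\dim\cH=d=(3g-3)+(2N-g+1)$, it suffices to show that for fixed
$\Sigma$ the maps $f$ in question depend on at most $2N-g-1$ parameters. Put
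$L=f^*\cO(1)$ and $i=h^1(L)$. For $i=0$ the bound follows from (a). Let $i\ge1$.
The pairs formed by an effective divisor of degree $N$ and a canonical divisor
containing it depend on at most $g-1$ parameters. So the polar divisor of $f$
depends on at most $g-i$ parameters, and $f$ on at most
$(g-i)+(N-g+1+i)=N+1$. \qed

\bigskip

Thus $\pi_1(P\setminus\Delta)=\Gamma$. As a stack, $P$ is the complement of the
zero section in a vector bundle of rank at least $2$ over an open part of
${\cal J}$. Removing complex codimension $2$ does not change $\pi_1$ or $H_2$.
Hence
\begin{equation}
\pi_1(P)=\pi_1(B)=\pi_1({\cal J}),\qquad H_1(P)=0,\qquad
H_2(P)=H_2({\cal J})\cong\ZZ^3 .
\end{equation}

\hd{2.4. Lemma.} {\it The set $\Delta$ is a hypersurface with three irreducible
components, each of which cuts out a hypersurface in every fibre $P_b$. There
is a closed subset $\Delta''\subset\Delta$, of codimension at least $2$ in every
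$P_b$, such that $\Delta'=\Delta\setminus\Delta''$ is smooth and transverse to
the fibres. The meridians of the three components are an exceptional tangency,
a cusp and a positive node.}

\pf By a {\it degeneracy} of $(s_1,s_2)$ we mean one of the following:

\smallskip
(i) a common zero $x$ of $s_1$ and $s_2$;

(ii) a point $u\in\PP^1$ and a divisor $3x$ on which $u_1s_1+u_2s_2$ vanishes;

(iii) the same with a divisor $2x+2y$, where $x=y$ is allowed.

\smallskip\noindent
A pair lies in $\Delta$ iff it has a degeneracy. By (3), the pairs with a
marked degeneracy of a given kind form an irreducible variety, proper over $P$,
whose fibres over $B$ have dimension $\dim P_b-1$.

A second degeneracy lowers this dimension. For two common zeros, or for two
different values of $u$, the conditions are independent. If a common zero $x$
is combined with a degeneracy $(u,Z)$, then either $x\notin Z$ and the
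conditions are independent, or $x\in Z$ and a second member of the pencil
satisfies one more condition with no new parameter. If two degeneracies have
the same $u$, then $u_1s_1+u_2s_2$ vanishes on a divisor $4x$, $3x+2y$ or
$2x+2y+2z$, which is a condition of codimension $3$ on this section
(cf.\ [DeOrZa, 3.1, 3.3]). So the set $\Delta''$ of pairs with more than one
degeneracy has codimension at least $2$ in each fibre, and the three varieties
map onto three distinct hypersurfaces.

Consider a pair with just one degeneracy. For the nearby points of $P$, in
suitable local coordinates on $\Sigma$ and $\PP^1$, the map $f=(s_1:s_2)$ is
described by a holomorphic function $\varepsilon$ on $P$ as follows. In case (i),
$f=f_0(\zeta)+\varepsilon/\zeta$, where $f_0$ is holomorphic and $f_0'(0)\ne0$.
In case (ii), $f=c+\varepsilon\zeta+\zeta^3$. In case (iii), $f$ has two simple
critical points whose values differ by $\varepsilon$. All the other critical
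points stay simple, with separate values. Thus $\Delta=\{\varepsilon=0\}$
locally, and $\Delta''$ is closed. By (3) the relevant jets of $s_1,s_2$ vary
freely, so $d\varepsilon\ne0$ along the fibre $P_b$.

The two colliding critical values differ by a quantity of order
$\varepsilon^{1/2}$, $\varepsilon^{3/2}$ and $\varepsilon$, respectively. In
case (i) a sphere of degree one splits off. This identifies the meridians. \qed

\hd{2.5. Lemma.} {\it The map $H_2(P\setminus\Delta)\to H_2(P)$ is zero.}

\pf By (4) and 2.2, we have to show that $e^2=e\cdot c=c^2=0$ for a family of
simple coverings $f:X\to\PP^1$ over a closed oriented surface $T$. Here
$c=f^*c_1(\cO(1))$, so $c^2=0$. The ramification surface $R\subset X$ is dual to
$e+2c$. The branch surface in $T\times\PP^1$ is the zero set of a binary form of
degree $d$ with coefficients in a line bundle of degree $c\cdot R$ on $T$. Its
discriminant does not vanish, so $c\cdot R=0$, that is, $e\cdot c=0$. Along $R$
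the second vertical derivative of $f$ trivializes a line bundle of class
$2e+2c$. Hence $e\cdot R=0$, and $e^2=0$. \qed

\hd{2.6.} {\it Proof of Theorem 2.1.} (a) The subgroup generated by $\cE$ is
normal. By Lemma 2.4 it contains the kernel of $\Gamma\to\pi_1(P)$. An
irreducible tangency maps in $\Mod_g$ to the Dehn twist along a non--separating
curve $\delta$, and the conjugates of this twist generate $\Mod_g$. In
$\pi_1(P)$, the commutators of the tangency with the elements of $H_1(\Sigma)$
give the class of $\delta$, whose orbit spans $H_1(\Sigma)$. So our subgroup
maps onto $\pi_1(P)$.

(b), (c) The Gysin sequence of $\Delta'\subset P\setminus\Delta''$ reads
$$H_1(\Delta')\to H_2(P\setminus\Delta)\to H_2(P)\to\ZZ^3\to H_1(\Gamma)\to0 .$$
The second map is zero by Lemma 2.5. So $H_2(P\setminus\Delta)$ is generated by
tubes over loops in $\Delta'$. Such a tube is a torus, one of whose circles is
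a meridian of $\Delta$. Since $H_2(P\setminus\Delta)$ maps onto $H_2(\Gamma)$, we
get (b). Also, $H_2(P)\cong\ZZ^3$ injects into $\ZZ^3$, which gives (c). \qed

\section{A complex curve with maximal braid monodromy}

\noindent{\bf 3.1. Theorem.} {\it There is a complex $(N,g)$--curve
$C\subset\FF_0$ whose word is universal.}

\bigskip

Such a curve amounts to a rational curve in a compactification of $\cH$. We
shall find one over the trigonal locus. The next lemma shows that special
points of $B$ carry as much monodromy as general ones.

\hd{3.2. Lemma.} {\it For every $b\in B$ the group $\pi_1(P_b\setminus\Delta)$
maps onto the kernel of $\Gamma\to\pi_1(B)$.}

\pf We use the following fact [No, Lemma 1.5; DeOrZa, Proposition 4.3]. Let
$P\to B$ be a morphism of smooth connected quasi--projective varieties which is
a smooth fibre bundle with connected fibres, and let $\Delta$ be a hypersurface
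containing no fibre. Then the sequence
$$\pi_1(P_b\setminus\Delta)\to\pi_1(P\setminus\Delta)\to\pi_1(B)\to1$$
is exact for general $b$.

Now let $b$ be arbitrary. By Lemma 2.4 there is a line $\ell\subset P_b$ which
misses $\Delta''$ and is transverse to $\Delta'$. Move it to a nearby line
$\ell'$ in a general fibre $P_{b'}$. Then $\ell\setminus\Delta$ and
$\ell'\setminus\Delta$ are isotopic in $P\setminus\Delta$. The line $\ell'$ meets
$\Delta\cap P_{b'}$ transversally at smooth points. So by Zariski's theorem
(see [Di, Ch.~4]), $\pi_1(\ell'\setminus\Delta)$ maps onto
$\pi_1(P_{b'}\setminus\Delta)$. \qed

\bigskip

Put $S=\FF_0$ for even $g$ and $S=\FF_1$ for odd $g$. Let $\phi$ be a fibre of
$S$, and let $A$ be the class of curves of genus $g$ with $A\cdot\phi=3$. It is
very ample, $A^2=3g+6$ and $\dim|A|=2g+7$.

\hd{3.3. Lemma.} {\it The monodromy group of the family of smooth curves in
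$|A|$ is $\Mod_g$. Outside a subset of codimension $2$ in $|A|$, the singular
members are irreducible and have one node.}

\pf By [BeEd], every mapping class is the lift of a braid under a simple
triple covering of the sphere. So the Hurwitz space of triple coverings has
monodromy group $\Mod_g$, and so does every dense Zariski open subset of it.
A triple covering embeds canonically in a ruled surface over $\PP^1$, and on
such a subset this surface is $S$ [Ma]. The identifications with $S$ form a
principal bundle with a connected structure group, and this bundle maps to the
space of smooth curves in $|A|$. This proves the first assertion (see also
[CrLa]).

The singular members form an irreducible hypersurface whose general point is
a curve with one node. The corresponding Dehn twists are conjugate and generate
$\Mod_g$. Hence they act non--trivially on homology, and the vanishing cycle
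does not separate. \qed

\hd{3.4. Construction of the curve}

\smallskip\noindent
Write $N=3a+r$ with $g+1\le r\le g+3$. Consider the pairs $(\Sigma,Q)$, where
$\Sigma\in|A|$ and $Q=(Q_1,\dots,Q_r)$ consists of distinct points of $\Sigma$.
They depend on $2g+7+r$ parameters. If the $Q_j$ are smooth points, put
$$L=\cO_\Sigma(a\phi+Q_1+\dots+Q_r).$$
Call the pair {\it regular} in either of two cases:

\smallskip
(i) $\Sigma$ is smooth and $(\Sigma,L)\in B$;

(ii) $\Sigma$ is irreducible with one node, the node and the points $Q_j$ impose
$r+1$ independent conditions on $|A|$, and $L$ is very ample with $H^1(L)=0$.

\smallskip
We claim that the other pairs depend on at most $2g+5+r$ parameters. Suppose
that $\Sigma$ is smooth. Special divisors have codimension $r-g+1\ge2$ in
$\Sigma^r$, and elsewhere the Abel--Jacobi map has fibres of dimension $r-g$. So
by Lemma 2.3(a) the non--regular $Q$ have codimension at least $2$.

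Suppose that $\Sigma$ is irreducible with one node. It is enough to see that a
general $Q$ is regular. The conditions are independent because $r+1\le2g+7$.
Since $r\ge g$, the bundle $L$ is a general line bundle of degree $N$. Write the
node as $xy=0$ and let $Z_0$ be the Cartier divisor $x^2+y^2=0$ supported there.
Every subscheme of length $2$ lies in a divisor $Z=Z_0+p+q$ of degree $6$, with
$p,q$ smooth points. If $H^1(L(-Z))\ne0$, then $L=\omega_\Sigma(Z-Z')$ with $Z'$
effective of degree $2g+4-N$. Such bundles depend on at most $2g+6-N<g$
parameters. Hence a general $L$ is very ample and has $H^1(L)=0$. In view of
Lemma 3.3, the claim follows.

Therefore, for general $Q\in S^r$, all the members
$\Sigma_t=\{F_0+tF_1=0\}$, $t\in\PP^1$, of a general pencil through $Q$ are
regular. By the independence in (ii), no node is a base point of the pencil.
So the total space $Y\subset S\times\PP^1$ is smooth. An Euler characteristic
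count gives $4+A^2+4(g-1)>0$ singular fibres. The direct image on $\PP^1$ of
$\cO_Y(a\phi+\sum Q_j\times\PP^1)$ is a vector bundle $V$ with fibres
$H^0(\Sigma_t,L)$.

Choose $l$ so large that $V(l)$ is generated by its sections, and take general
$s_1,s_2\in H^0(V(l))$. Then $(s_1,s_2)$ vanishes for no $t$. Over the smooth
members it defines a curve in $P$ which misses $\Delta''$ and is transverse to
$\Delta'$, by Lemma 2.4 and Bertini's theorem. This curve meets all three
components of $\Delta$ if $l$ is large. Indeed, its intersection number with a
component grows linearly in $l$, with slope equal to the degree of that
component in a fibre of $P$.

On a nodal member, $(s_1:s_2)$ is a general pencil of hyperplane sections. It
has no base point and is simply branched away from the node. Its member through
the node is transverse to both branches and is reduced elsewhere. Since $Y$ is
smooth, the local braid monodromy at such a value of $t$ is an irreducible
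tangency.

Let $C\subset\PP^1\times\PP^1=\FF_0$ be the closure of the set of pairs $(t,y)$
such that $y$ is a branch point of $(s_1:s_2):\Sigma_t\to\PP^1$, for general $t$.
At each of the finitely many special values of $t$ exactly two branch points
collide, and the local monodromy is a letter of $\cE$. So the algebraic curve
$C$ has local equations $y^2=t$, $y^2=t^2$ or $y^2=t^3$ there. Thus $C$ is a
complex $(N,g)$--curve. Its word has product $1$, its letters lie in $\cE$, and
all four types occur.

\hd{3.5.} {\it Proof of Theorem 3.1.} Let $M\subset\Gamma$ be the subgroup
generated by these letters. By Lemma 1.2 and Theorem 2.1(a), it suffices to
prove that $M$ is normal. For this we vary the construction, as is done for
families of rational curves in [Ko].

Let $T$ be the smooth irreducible variety of regular pairs $(\Sigma,Q)$ such that
$\Sigma$ is smooth and $Q$ imposes independent conditions on $|A|$. The map
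$\pi_1(T)\to\pi_1(B)$ is onto, by Lemma 3.3 and because $\pi_1(\Sigma^r)$ maps
onto $\pi_1(\Pic^N(\Sigma))$. Put $T'=T\times_B(P\setminus\Delta)$. This is a dense
open subset of a projective bundle over $T$, so $\pi_1(T')$ maps onto $\pi_1(T)$.
Together with Lemma 3.2 this shows that $\pi_1(T')\to\Gamma$ is onto.

Fix $l$. Let $\Pi$ be a smooth dense Zariski open set of data
$(Q,F_0,F_1,s_1,s_2)$ on which the construction 3.4 works, the number of special
values of $t$ is constant, and $t=0$ is not special. Evaluation at $t=0$ gives a
morphism $\Pi\to T'$. Given a point of $T'$, the form $F_0$ is determined up to
a scalar and $F_1$ runs through a vector space. Then $(s_1,s_2)$ runs through
the vector space of pairs whose value at $0$ lies on a given line. So $\Pi$ is
obtained from $T'$ by passing successively to vector bundles and to dense open
subsets. Hence $\pi_1(\Pi)\to\pi_1(T')$ is onto.

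Finally, let $\Pi'\subset\Pi\times\PP^1$ be the complement of the special values.
It is a fibre bundle over $\Pi$ with the section $t=0$, and it maps to $\cH$.
The homomorphism $\pi_1(\Pi')\to\Gamma$ is onto, since this is already so on the
section. The fundamental group of a fibre maps to a normal subgroup of
$\pi_1(\Pi')$, whose image in $\Gamma$ is $M$. Therefore $M$ is normal. \qed

\section{Proof of Theorems 0.2 and 0.3}

Let $C$ be the curve of Theorem 3.1 and let $U$ be its word. Changing the gluing
in a fibre sum with $C$ conjugates $U$ by an element of $\Gamma$, which has no
effect by Lemma 1.3. Choose the coordinate $t$ on the base so that $0$ and
$\infty$ are not special. The inverse image of $C$ under
$(t,y)\mapsto(t^k,y)$ is a complex $(N,g)$--curve with the word $U^k$. So it is
isotopic to $C_k$.

\hd{4.1.} {\it Proof of Theorem 0.2.} Let $w_1,w_2$ be the words of $D_1,D_2$.
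Both have product $z^n$. By (1) they have the same total number of tangencies.
If the numbers of reducible fibres of each type agree, then $w_1$ and $w_2$ have
the same number of letters of every type. By Theorem 2.1(b) and Proposition
1.4(a), $w_1\cdot U^k=w_2\cdot U^k$ for large $k$. Hence $D_1\#C_k$ and
$D_2\#C_k$ are isotopic.

Conversely, if these sums are isotopic for some $k\ge1$, then by Lemma 1.5 the
words $w_1\cdot U^k$ and $w_2\cdot U^k$ have the same number of letters of each
type. So do $w_1$ and $w_2$. \qed

\hd{4.2.} {\it Proof of Theorem 0.3.} By Theorem 2.1(c), we can take $W,m,k$ as
in Proposition 1.4(b). Let $D_1,D_2\subset\FF_0$ be the curves with the words
$W\cdot U$ and $U^{k+1}$. They have the same numbers of cusps, nodes and
tangencies, and so by (1) they are homologous. For any $(N,g)$--curve $C'$, the
word of $D_1\#C'$ has the central factor $U$, and it has $m$ more exceptional
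tangencies than the word of $D_2\#C'$. By Lemma 1.5 the two sums are not
isotopic. \qed

\bigskip\noindent{\it Remark.} Two things are not decided here. The first is
whether the criterion of Theorem 0.2 remains valid for $g<6$ or $N<g+12$. The
second is the further question of [Au2] whether $C$ can be chosen so that the
sum $D\#C$ is itself isotopic to a complex curve.

\bigskip
\begin{center}{\LARGE References}\end{center}

{\footnotesize\parindent=0pt\parskip=2pt

[Au1] D. Auroux. {\sl Symplectic 4-manifolds as branched coverings of
$\mathbb{CP}^2$}, Invent. Math. 139 (2000), 551--602

[Au2] D. Auroux. {\sl Some open questions about symplectic 4-manifolds, singular
plane curves and braid group factorizations}, in: European Congress of
Mathematics, Z\"urich: Eur. Math. Soc., 2005, 23--40; arXiv:math/0410119

[Au3] D. Auroux. {\sl A stable classification of Lefschetz fibrations}, Geom.
Topol. 9 (2005), 203--217

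[AuKa] D. Auroux, L. Katzarkov. {\sl Branched coverings of $\mathbb{CP}^2$ and
invariants of symplectic 4-manifolds}, Invent. Math. 142 (2000), 631--673

[AuKuSh] D. Auroux, Vik. S. Kulikov, V. Shevchishin. {\sl Regular homotopy of
Hurwitz curves}, Izv. Math. 68 (2004), 521--542

[BeEd] I. Berstein, A. Edmonds. {\sl On the construction of branched coverings
of low-dimensional manifolds}, Trans. Amer. Math. Soc. 247 (1979), 87--124

[CrLa] R. Cr\'etois, L. Lang. {\sl The vanishing cycles of curves in toric
surfaces I}, Compos. Math. 154 (2018), 1659--1697

[DeOrZa] G. Dethloff, S. Orevkov, M. Zaidenberg. {\sl Plane curves with a big
fundamental group of the complement}, Amer. Math. Soc. Transl. (2) 184 (1998),
63--84; arXiv:alg-geom/9607006

[DiEd] S. Diaz, D. Edidin. {\sl Towards the homology of Hurwitz spaces},
J. Differential Geom. 43 (1996), 66--98

[Di] A. Dimca. {\sl Singularities and topology of hypersurfaces}, New York:
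Springer, 1992

[EbRW] J. Ebert, O. Randal-Williams. {\sl Stable cohomology of the universal
Picard varieties and the extended mapping class group}, Doc. Math. 17 (2012),
417--450

[FrVo] M. Fried, H. V\"olklein. {\sl The inverse Galois problem and rational
points on moduli spaces}, Math. Ann. 290 (1991), 771--800

[KhKu] V. Kharlamov, Vik. S. Kulikov. {\sl On braid monodromy factorizations},
Izv. Math. 67 (2003), 499--534

[Kl] P. Kluitmann. {\sl Hurwitz action and finite quotients of braid groups},
in: Braids, Contemp. Math. 78 (1988), 299--325

[Ko] J. Koll\'ar. {\sl Fundamental groups of rationally connected varieties},
Michigan Math. J. 48 (2000), 359--368

[Ma] A. Maroni. {\sl Le serie lineari speciali sulle curve trigonali}, Ann. Mat.
Pura Appl. 25 (1946), 343--354

[No] M. V. Nori. {\sl Zariski's conjecture and related problems}, Ann. Sci.
\'Ecole Norm. Sup. 16 (1983), 305--344

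[Sm] I. Smith. {\sl Lefschetz pencils and divisors in moduli space}, Geom.
Topol. 5 (2001), 579--608

}

\end{document}
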